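\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\spn}{\operatorname{sp}}

\begin{document}

\title{Rapid Mixing of Recombination Markov Chains in Planar Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
A districting plan is often tested for gerrymandering by comparing it with random plans produced by a Markov chain. The chains in use move among population-balanced plans by merging and splitting spanning trees. Whether they reach every plan is known in few cases, such as three districts on a lattice triangle or rectangle. No polynomial bound on their mixing time has been available on these lattices for three or more districts.

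We prove such a bound, from every starting plan, for any fixed number $k$ of districts and any fixed small population tolerance. It holds on polygonal regions of the square and triangular lattices, on more general planar meshes, and with nonuniform populations. It applies to heat-bath recombination, to a recombination chain whose steps take polynomial time, and to the Balanced Up-Down walk. For three districts we use the usual tolerance of $\pm\varepsilon$. For more districts we use an explicit rule lying between $\pm\varepsilon$ and $\pm(\varepsilon+\theta)$, with $\theta>0$ arbitrarily small; with $\theta=0$ the theorem is false for four districts. The proof retracts the districts toward short paths, heaviest first, and refills the vacated space by Wilson's cycle popping. A single event of constant probability keeps every population change small.

\section{Introduction}

To decide whether a districting plan is unusual, one needs to know what a usual plan looks like. A standard approach is to draw many random plans that obey the same rules, most often with a recombination Markov chain~\cite{recom,revrecom}. Such a chain repeatedly merges two districts and divides their union again.

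Two questions underlie this method. Can the chain reach every plan? If so, how long does it take to forget where it started? Cannon~\cite{cannon} answered the first question for three districts on a triangle in the triangular lattice, and identified the second as a long-term goal of the area. This paper answers both questions for any fixed number of districts, when the population tolerance is a fixed percentage.

\subsection{Dual Graphs, Balance, and Recombination}\label{sec:defs}

A region is modeled by a plane graph $G=(V,E)$ with $N$ vertices. Vertex $v$ has population $p(v)\ge0$, and the total population is $1$. A \emph{plan} is an unordered partition of $V$ into $k\geq 2$ sets, called \emph{districts}, that induce connected subgraphs. Districts need not be simply connected.

\begin{defn}
Let $D$ be a simple polygon. A \emph{mesh} of $D$ is a sequence of $2$-connected plane graphs $G_n$, drawn in $D$ with straight edges and carrying populations $p_n$, with the following properties.
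\begin{enumerate}[label=(M\arabic*),nosep]
\item The degrees are at most a constant $\Delta$, and the length of the longest edge tends to $0$.
\item For some constant $\Lambda$, every finite union $K$ of closed polygons has $\limsup_n p_n(K)\le\Lambda\cdot\mathrm{area}(K)$.
\item For every polygonal path $\gamma$ in the interior of $D$ and every $\rho>0$, there is $c>0$ such that the following holds for large $n$. With probability at least $c$, simple random walk from a suitable vertex has an initial segment within uniform distance $\rho$ of $\gamma$, up to reparametrization.
\end{enumerate}
\end{defn}

Rescaled $n\times n$ grids are meshes, provided each vertex has population $O(1/N)$. So are triangles in the triangular lattice, and all other lattice polygons, convex or not. In these examples (M3) follows from the invariance principle.

A \emph{balance rule} is a nonempty set $\cW$ of permitted population vectors $m=(m_1,\dots,m_k)$, with $\sum m_i=1$, that is invariant under permutations. We always assume $|m_i-1/k|<1/k^2$ for $m\in\cW$. The usual rule, which we call $\pm\varepsilon$, requires $|m_i-1/k|\le\varepsilon/k$ for all $i$. Let $\sigma_j(m)$ be the sum of the $j$ largest coordinates of $m$. The \emph{beveled rule} $\cW(\varepsilon,\theta)$ requires
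\begin{equation}\label{eq:bevel}
\sigma_j(m)\le b_j:=\frac jk+\varepsilon\,\frac{\min(j,k-j)}{k}+\theta\,\frac{j(k-j)}{k^2}\qquad(0\le j\le k).
\end{equation}
It accepts every vector within $\pm\varepsilon$. The cases $j=1$ and $j=k-1$ show that it accepts only vectors within $\pm(\varepsilon+\theta)$. In particular, $\cW(\varepsilon,0)$ is the rule $\pm\varepsilon$.

Let $\Omega$ be the set of plans permitted by $\cW$. The \emph{spanning tree distribution} $\pi$ on $\Omega$ gives a plan $P$ probability proportional to $\spn(P)$, the product of the numbers of spanning trees of its districts. A \emph{$k$-forest} is a spanning forest with exactly $k$ trees. Let $\cF$ be the set of $k$-forests whose trees form a plan in $\Omega$. Thus $\pi$ is the law of the plan of a uniform member of $\cF$. We write $F\sim F'$ if two members of $\cF$ differ by a \emph{swap}, meaning that one edge is removed and another is added.

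We study four chains. Each is made lazy by staying put with probability $1/2$.
\begin{itemize}
\item \emph{Heat-bath ReCom}, on $\Omega$. Choose two districts uniformly and resample them from $\pi$, conditional on the others. This amounts to repeating the proposal of Reversible ReCom~\cite{revrecom} on the chosen pair until it is accepted.
\item The \emph{forest walk}, on $\cF$. Choose $e,e'\in E$ uniformly, and move to $F-e+e'$ if it belongs to $\cF$.
\item \emph{Swap ReCom}, on $\Omega$. Draw a uniform spanning tree in each district, take one step of the forest walk, and forget the trees. This changes at most two districts and takes polynomial time.
\item The \emph{Balanced Up-Down (BUD) walk}~\cite{bud}, on the spanning trees that contain a member of $\cF$. Add a uniform non-tree edge. Then delete an edge of the resulting cycle, uniformly among those whose deletion gives another such tree.
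\end{itemize}
All four are reversible. The stationary distribution is $\pi$ for the chains on $\Omega$, and uniform for the other two.

\subsection{Irreducibility and Mixing of Recombination}

A chain is \emph{irreducible} if every state can reach every other. Its \emph{mixing time} is the number of steps needed, from the worst starting state, to come within total variation distance $1/4$ of stationarity.

Recombination is irreducible under very loose size constraints~\cite{akitaya}. Under tight constraints, Cannon's theorem~\cite{cannon} covers three districts whose sizes may vary by one vertex. Akitaya et al.\ later strengthened it and extended it to rectangular grids, still for three districts; see the accounts in~\cite{bud,emre}. Under exact balance there are plans that admit no move at all~\cite{locked,emre}.

For mixing, the known results on these chains are negative. Charikar, Liu, Liu and Vuong~\cite{charikar} found grid subgraphs on which ReCom mixes exponentially slowly. Gold~\cite{gold} found three-district plans on the full square grid that Reversible ReCom takes exponential time to leave, even with a constant tolerance. The authors of~\cite{bud} leave the mixing time of the BUD walk open.

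\subsection{Results}

\begin{thm}\label{thm:main}
Fix a mesh, a number of districts $k$, and one of the following balance rules, with $\varepsilon>0$:
\begin{enumerate}[label=(\alph*),nosep]
\item the rule $\pm\varepsilon$, where $k\le3$ and $\varepsilon<1/k$;
\item the beveled rule $\cW(\varepsilon,\theta)$, where $k$ is arbitrary, $\theta>0$ and $\varepsilon+\theta<1/k$;
\item the rule $\sum_i|m_i-1/k|\le\varepsilon$, where $k$ is arbitrary and $\varepsilon<2/k^2$.
\end{enumerate}
There is a constant $C$ such that, for all large $n$, heat-bath ReCom, swap ReCom, the forest walk and the BUD walk are irreducible and have mixing time at most $N^C$.
\end{thm}

The same bound holds for any chain that takes a swap ReCom step with fixed positive probability and otherwise takes a step that is reversible for $\pi$. Thus occasional swaps make Reversible ReCom rapidly mixing from every plan, including those of~\cite{gold}.

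Theorem~\ref{thm:main} follows from a Poincar\'e inequality, Theorem~\ref{thm:poincare}, which holds for every balance rule with a simple stability property. The restriction $k\le3$ in (a) cannot be dropped: Proposition~\ref{prop:four} shows that the forest walk is reducible for four districts under the rule $\pm\frac1{10}$.

\subsection{Related Work}

{\bf Sampling by rejection:} Without balance constraints, the edge-exchange walks on trees and forests mix rapidly~\cite{fm,alov}. Charikar et al.~\cite{charikar} proposed running the walk on forests and discarding unbalanced samples. Cannon, Pegden and Tucker-Foltz~\cite{cpt} proved that this gives a polynomial-time sampler on grids for fixed $k$. That does not bound the mixing time of a chain confined to balanced states, since a large subset of an expander may have bottlenecks or be disconnected.

\smallskip\noindent{\bf Flip chains:} Frieze and Pegden~\cite{fp} proved subexponential mixing for certain single-vertex chains on partitions of grid-like graphs.

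\smallskip\noindent{\bf Proof techniques:} We use Wilson's stacks~\cite{wilson} within a multicommodity flow argument in the sense of Sinclair~\cite{sinclair}. Steering Wilson's walks along prescribed curves to obtain balance is an idea from~\cite{cpt}. Shrinking districts in turn so as to preserve balance is in the spirit of the Unwinding Lemma of~\cite{cannon}.

\subsection{Discussion and Next Steps}

Theorem~\ref{thm:main} is asymptotic. Its exponent grows quickly with $k$ and with the inverse tolerance, so it does not prescribe practical run lengths. The tolerance must be a fixed fraction of the population, so the theorem does not contain the $\pm1$ result of~\cite{cannon}. It also says nothing about the original, non-reversible ReCom chain. For heat-bath ReCom it counts steps, and a step implemented by redrawing trees can be slow~\cite{gold}; swap ReCom and the forest walk have no such cost. The main remaining problems are to allow $k$ to grow and to allow the tolerance to shrink.

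\section{Proof Overview}

We route every balanced forest $F_0$ to one fixed random target, without sending too much flow through any forest.

\subsection{Seeds and Fences}

Along the route we remember less and less of $F_0$. The remembered part, called a \emph{seed}, consists of one subtree in each district. The rest of the forest is random. We arrange that a forest contains only polynomially many possible seeds, and this bounds the congestion.

When a leaf is removed from a seed, the random tree hanging from it is redistributed, and only that leaf's district can lose population. Removing leaves from the heaviest district therefore tends to improve balance. The difficulty is that one hanging tree may hold a large share of the population. We generate the random forests for all seeds from the same stacks, and use the following fact.

\begin{lem*}[Fence Lemma, informal; see Lemma~\ref{lem:fence}]
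Suppose the stacks inside an annulus allow a cycle around its hole to be popped. Then for every seed that crosses the annulus, no branch starting in the hole gets past the annulus.
\end{lem*}

We cover most of $D$ by the holes of finitely many thin annuli. Each annulus is crossed by one of $k$ short paths of $F_0$, which we call \emph{footholds} and keep in the seed. With constant probability all the annuli contain such cycles. Then all hanging trees are small, for all these seeds at once.

\subsection{Retraction}

The initial forest may be very atypical, so randomizing its fine structure may take population from a district that has none to spare. We divide that structure into boundedly many \emph{cells}. A cell shared by two districts is randomized only when both are nearly the heaviest. When a heavy district must retreat along a cell that is not yet randomized, it hands its side of the cell to a lighter district. A potential function shows that the cells need to be redrawn only boundedly many times.

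\subsection{Reaching the Target}

Eventually only the footholds remain. We surround each by an independent random cycle in its own district. These cycles guarantee balance by themselves, so the footholds can be forgotten too.

\section{Preliminary Lemmas and Fences}

Throughout, $n$ is large. \emph{Constants} and \emph{bounded} quantities may depend on the mesh, on $k$ and on $\cW$, but not on $n$ or on any forest. We write $\poly$ for a factor bounded by a constant power of $N$. A region of the plane is identified with the set of vertices in it.

\subsection{Stable balance rules}

\begin{defn}
A population vector $m'$ is an \emph{$\eta$-successor} of $m$ if, for every $i$,
\[
m_i'\ge m_i\qquad\text{or}\qquad m_i'\ge\max_j m_j'-\eta .
\]
A balance rule is \emph{stable} if, for some $\eta>0$, it contains all $\eta$-successors of its members.
\end{defn}

Note that a stable rule contains every vector whose coordinates differ by at most $\eta$.

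\begin{lem}\label{lem:stable}
The rules in Theorem~\ref{thm:main} are stable.
\end{lem}
\begin{proof}
Let $m'$ be an $\eta$-successor of $m\in\cW$. In cases (a) and (b) the sequence in \eqref{eq:bevel} is strictly concave, so we may choose $\eta<2b_j-b_{j-1}-b_{j+1}$ for all $0<j<k$. Let $j$ maximize $\sigma_j(m')-b_j$, and suppose the maximum is positive. Then $0<j<k$, and
\[
2\sigma_j(m')-\sigma_{j-1}(m')-\sigma_{j+1}(m')>\eta .
\]
The left side is the gap between the $j$th and $(j+1)$st largest coordinates of $m'$. Hence none of the $k-j$ smallest coordinates has decreased. This gives $\sigma_j(m')\le\sigma_j(m)\le b_j$, a contradiction.

In case (c) take $\eta=\varepsilon/(2k)$. If $\max m'\ge1/k+\eta$, no coordinate that ends below $1/k$ has decreased, so the total deviation has not grown. Otherwise the total deviation is at most $2k\eta=\varepsilon$.
\end{proof}

From now on $\cW$ is any stable rule, with parameter $\eta\le1$, and we set
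\[
s=\frac{\eta}{4k^2},\qquad \kappa=\frac{s}{50k^2},\qquad \zeta=3\kappa .
\]

\subsection{Seeds and stacks}

A \emph{seed} $x$ is a subforest of $G$ with exactly $k$ trees. We write $X$ for its vertex set. Let $\Ext(x)$ be the set of $k$-forests that contain $x$ and keep its trees in different components. In such a forest, the \emph{branch} of a vertex $v$ is the path from $v$ to $X$; it is trivial if $v\in X$.

Members of $\Ext(x)$ correspond to spanning trees of the multigraph $G/X$, in which $X$ is identified to one vertex. For $U\subsetneq V$, let $\tau(U)$ be the principal minor of the Laplacian of $G$ indexed by $U$. The matrix-tree theorem gives $|\Ext(x)|=\tau(V\setminus X)$.

Give each vertex an infinite stack of arrows, each pointing to an independent uniform neighbor. Write $\omega$ for all the stacks. If the top arrows contain a directed cycle, we may \emph{pop} it by removing its arrows. We regard a popped cycle as a set of stack entries. Given a nonempty set $X$ of \emph{roots}, only cycles avoiding $X$ may be popped. We use these results of Wilson~\cite{wilson}.
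\begin{enumerate}[label=(W\arabic*),nosep]
\item Almost surely popping terminates, and the set of popped cycles does not depend on the order.
\item The final top arrows outside $X$ form a uniform spanning tree of $G/X$.
\item If a random walk takes its steps from the stacks, then erasing its loops chronologically pops those loops.
\end{enumerate}
Let $F(x,\omega)$ consist of $x$ and the final top arrows outside $X$. For fixed $x$ it is uniform on $\Ext(x)$. If some roots are removed, we can continue popping from where we stopped. So (W1) implies:
\begin{enumerate}[label=(W4),nosep]
\item Removing roots changes only the branches that ended at those roots.
\end{enumerate}

We need three more standard facts. Write $\bar f(\cK)$ for the average of $f$ over a set $\cK$.
\begin{itemize}
\item Edge exchange on the spanning trees of any connected multigraph has an inverse polynomial spectral gap~\cite{fm,alov}. Thus for $\cK=\Ext(x)$ and any real function $f$,
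\begin{equation}\label{eq:exchange}
\sum_{F\in\cK}\bigl(f(F)-\bar f(\cK)\bigr)^2\le\poly\sum_{\substack{F,F'\in\cK\\ \text{one swap apart}}}\bigl(f(F)-f(F')\bigr)^2 .
\end{equation}
\item Koteljanskii's inequality~\cite[Section 7.8]{hj} says $\tau(S\cup T)\,\tau(S\cap T)\le\tau(S)\,\tau(T)$. Hence
\begin{equation}\label{eq:kot}
\frac{\tau(A\setminus Y)}{\tau(A)}\le\frac{\tau(U\setminus Y)}{\tau(U)}\qquad\text{for }Y\subseteq A\subseteq U\subsetneq V.
\end{equation}
\item Let $Y$ be a path in $A\subsetneq V$ from $v$ to $w$. For a walk from $v$ stopped on leaving $A$, the expected number of times at which its loop erasure equals $Y$ is
\begin{equation}\label{eq:lerw}
\deg(w)\,\tau(A\setminus Y)/\tau(A).
\end{equation}
This is the Green's function product formula for loop erasure~\cite[Chapter 9]{ll}, combined with Cramer's rule.
\end{itemize}

\subsection{The Fence Lemma}

An \emph{annulus} $A$ is the open region between two nested simple polygons in the interior of $D$. Its \emph{hole} is the closed inner polygon, and its \emph{disk} is the closed outer polygon. A \emph{fence} is a cycle of $G$ drawn in $A$ that surrounds the hole. A \emph{lasso} is a path in $A$ whose last vertex is adjacent to an earlier vertex, closing a fence. We say that $\omega$ \emph{fences} $A$ if some sequence of pops, using only vertices of $A$, ends by popping a fence.

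\begin{lem}\label{lem:exists}
For each annulus $A$ there is $c>0$ such that, for large $n$, the stacks fence $A$ with probability at least $c$, and $\sum_{Y\text{ lasso}}\tau(A\setminus Y)\ge c\,\tau(A)$.
\end{lem}
\begin{proof}
Give $A$ piecewise linear coordinates in $(\mathbb R/\mathbb Z)\times(0,1)$. Let $\gamma$ be the path whose lift to $\mathbb R\times(0,1)$ has successive corners $(0,\frac14)$, $(0,\frac34)$, $(\frac12,\frac12)$, $(\frac32,\frac12)$. By (M3), with probability bounded below a walk follows $\gamma$ closely.

Suppose every loop erased from such a walk is contractible in $A$. Then its loop erasure lifts to a path inside the trace of the lifted walk, with the same endpoints. This path crosses a small square centered at $(0,\frac12)$ vertically. It crosses the translate of that square centered at $(1,\frac12)$ horizontally. So the loop erasure intersects itself, which is impossible.

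Hence some erased loop is a fence, and (W3) gives the first claim. Just before that loop is erased, the loop erasure is a lasso. Summing \eqref{eq:lerw} over lassos gives the second claim, after dividing $c$ by $\Delta$.
\end{proof}

\begin{lem}[Fence Lemma]\label{lem:fence}
Suppose $\omega$ fences $A$. Let $x$ be any seed containing a path from the hole of $A$ to a vertex outside its disk. In $F(x,\omega)$, every branch starting in the hole has all its vertices in the disk.
\end{lem}
\begin{proof}
Let $C_1,\dots,C_r$ be a sequence of pops in $A$ with $C_r$ a fence. By planarity, $C_r$ contains a vertex of $X$. Choose $u\in X\setminus A$. Both this sequence and the popping for roots $X$ are legal for the single root $u$. By (W1), each $C_j$ is therefore either popped entirely for roots $X$, or has none of its entries removed. The cycle $C_r$ is not popped, since it meets $X$.

Let $W\subseteq A$ be the set of vertices on the unpopped cycles among $C_1,\dots,C_r$. At each vertex, the entries used by $C_1,\dots,C_r$ form an initial segment of the stack. So the final top arrow at any $v\in W\setminus X$ belongs to an unpopped $C_j$, and points into $W$. Thus a branch that enters $W$ stays in $W$. A branch from the hole either stays inside the fence or meets it, and the fence lies in $W$.
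\end{proof}

\subsection{Blocks, footholds, and petals}

We first fix annuli $A_1,\dots,A_k$ with disjoint disks, together with closed polygons $B_i^\circ$ in the interiors of their holes $B_i$, such that
\begin{equation}\label{eq:blocks}
|p(B_i)-1/k|\le\kappa,\qquad p\bigl(V\setminus\textstyle\bigcup_i B_i^\circ\bigr)\le\kappa/2 .
\end{equation}
We call the $B_i$ \emph{blocks}. To construct them, identify $D$ with the unit square by a piecewise linear homeomorphism, and take a large constant $M$. By (M2), strips of width $3/M$ have population as small as we wish. Cut the square at multiples of $1/M$ into $k$ vertical slabs of nearly equal population. Shrink the $i$th slab by $1/M$, $2/M$ and $3/M$ on all sides to obtain the disk of $A_i$, the hole $B_i$, and $B_i^\circ$. The blocks may depend on $n$, but they come from a finite list. They do not depend on any forest.

\begin{lem}\label{lem:petals}
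There is a finite list of annuli, independent of $n$, with the following property. For each $F_0\in\cF$, we can number its trees $T_1,\dots,T_k$, choose paths $Q_i\subseteq T_i$ lying in $B_i$, and choose annuli from the list, called \emph{petals}, so that:
\begin{enumerate}[label=(\roman*),nosep]
\item $Q_i$ and all but at most two components of $T_i-Q_i$ have total population at most $\kappa$;
\item the petals have disjoint disks, each contained in a block;
\item for each petal in $B_i$, the path $Q_i$ has a vertex in its hole and a vertex outside its disk;
\item each petal hole has population at most $\kappa$, as does the set $V_0$ of vertices in no petal hole.
\end{enumerate}
\end{lem}
\begin{proof}
Any $j$ trees of $F_0$ have population at least $(j-1)/k+1/k^2$. This exceeds $(j-1)(1/k+\kappa)+\kappa$, so by \eqref{eq:blocks} they meet at least $j$ of the sets $B_i^\circ$. By Hall's theorem we can number the trees so that $T_i$ meets $B_i^\circ$.

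By (M2), each $T_i$ has Euclidean diameter bounded below. So for a small constant $\rho$, it contains a path that starts in $B_i^\circ$ and stops on first reaching distance $\rho$ from its start. This path lies in a fixed compact subset of the interior of $B_i$. Choose $\lceil1/\kappa\rceil$ disjoint subpaths of it, each with diameter bounded below. Assign each vertex of $T_i$ to the vertex of the whole path that is nearest in $T_i$. Some subpath receives population at most $\kappa$. Call it $Q_i$; then (i) holds.

Let $J\ge2$ be a large constant. Choose $J$ vertices $y_1,\dots,y_J$ of $Q_i$ whose mutual distances are bounded below. Take $J$ disjoint closed polygons in the interior of $B_i$, each of area at most $\mathrm{area}(D)/J$, covering all but a tiny area of $B_i$. Join an interior point of the $j$th polygon to $y_j$, using disjoint polygonal arcs. A piecewise linear homeomorphism supported near these arcs moves each chosen point to $y_j$, and changes areas as little as we wish. Use the images of the polygons as holes, and surround them by thin annuli.

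These annuli satisfy (ii) and (iii), and (M2) gives (iv). They also work for all tuples close to $(y_1,\dots,y_J)$. The possible tuples lie in a compact set of tuples of distinct interior points of $B_i$, so finitely many annuli suffice.
\end{proof}

We call the paths $Q_i$ \emph{footholds}. Fix these choices for each $F_0$, and let $\cA=\cA(F_0)$ be the event that $\omega$ fences every petal. The petals are disjoint and come from a finite list. So Lemma~\ref{lem:exists} shows that $\Pr(\cA)$ is at least a positive constant.

\begin{lem}\label{lem:small}
Suppose $\cA$ holds and the seed $x$ contains the footholds. Then in $F(x,\omega)$:
\begin{enumerate}[label=(\alph*),nosep]
\item branches from a petal hole stay in that petal's disk;
\item the vertices whose branches end at a given $z\in X$ lie in the union of $V_0$ and one petal hole, which has population at most $2\kappa$;
\item the vertices whose branches end on $Q_i$ have population at most $1/k+2\kappa$.
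\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the Fence Lemma. Part (b) follows because $z$ lies in at most one petal disk. The vertices in (c) lie in $V_0\cup B_i$.
\end{proof}

\section{Retraction Procedure for Balanced Forests}

Until Section~\ref{sec:together}, fix $F_0\in\cF$ and $\omega\in\cA$. We shrink the seed from $F_0$ to the footholds. Every seed $x$ will have one foothold in each tree. The \emph{current forest} is $F(x,\omega)$. Its tree containing $Q_i$ has \emph{color} $i$ and population $m_i$.

For a set $\cU$ of faces of $G$, possibly including the outer face, let $V(\cU)$ be the set of vertices on those faces. Let $\partial\cU$ be the set of edges with exactly one side in $\cU$. Every vertex has even degree in $\partial\cU$. A vertex is \emph{interior} to $\cU$ if all its faces are in $\cU$.

\begin{defn}
A \emph{state} is a seed $x$ together with a set $\cU$ of \emph{pinned} faces such that $V(\cU)\subseteq X$. It has \emph{complexity} at most $L$ if:
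\begin{enumerate}[label=(C\arabic*),nosep]
\item at most $L$ edges of $\partial\cU$ are not in $x$;
\item $X$ is the union of $V(\cU)$ and at most $L$ paths of $x$;
\item at most $L$ edges of $x$ are not in $F_0$.
\end{enumerate}
\end{defn}

We start with $x=F_0$ and all faces pinned. This state has complexity $0$.

\subsection{The Cell Lemma}

\begin{lem}[Cell Lemma]\label{lem:cells}
Let $(x,\cU)$ have complexity at most $L$, and let $\delta>0$. There is a partition of $\cU$ into \emph{cells}, and a set of edges called \emph{gates}, both of size bounded in terms of $L$, $k$ and $\delta$, with the following properties. For each cell $\phi$, every edge of $\partial\phi$ is in $x$ or is a gate. Moreover, $\phi$ is one of two types:
\begin{itemize}[nosep]
\item \emph{plain}: no edge with both sides in $\phi$ joins different colors;
\item a \emph{ribbon}: $V(\phi)$ has exactly two colors, $\partial\phi$ is a cycle made of two gates and one path of $x$ in each color, and the interior vertices of $\phi$ have population at most $\delta$.
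\end{itemize}
\end{lem}
\begin{proof}
Let $F$ be the current forest. Let $F^*$ be the subgraph of the planar dual whose nodes are all the faces and whose edges are those not in $F$. It is connected because $F$ is acyclic, and it has $k-1$ independent cycles by Euler's formula. It has no loops, since $G$ is $2$-connected. An edge with both ends in $X$ lies in $F$ only if it lies in $x$. So the edges of $\partial\cU\setminus x$ belong to $F^*$.

Repeatedly delete leaves of $F^*$, except those whose edge is in $\partial\cU$. Call the result $K$. The deleted parts are trees hanging from nodes of $K$. If an edge $e$ joins different colors, then $F+e$ is acyclic, so $F^*-e$ is connected. Thus $e$ lies on a cycle of $F^*$ and belongs to $K$.

The graph $K$ has at most $2L$ leaves and $k-1$ independent cycles. So only boundedly many of its edges meet nodes of degree other than two. Make these edges gates. Also make gates of the edges in $\partial\cU\setminus x$, and of the edges of $K$ at one arbitrary node. The components of $K$ minus the gates are now paths, possibly single nodes, and each gate joins two different components.

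Assign the population of each vertex to one of its faces. Give each node of $K$ the weight of its own face and of the trees hanging from it. The total weight is $1$. By adding $O(1/\delta)$ gates along the paths, we ensure that every component with more than one node has weight at most $\delta$.

Each component of $F^*$ minus the gates lies entirely inside or entirely outside $\cU$. Those inside are the cells. An edge of $\partial\phi$ has both ends in $X$, so it is in $x$ or is a gate.

Suppose $\phi$ is not plain. Then its part of $K$ is a path with at least two nodes, each of degree two in $K$, and with a gate at each end. Some edge of this path joins different colors, say $i$ and $j$. Each face on the path has at most two edges joining different colors. If it has one such edge, it has a second with the same pair of colors. Hence all edges of the path, and both gates, join colors $i$ and $j$. No other edge on a face of $\phi$ joins different colors, so $V(\phi)$ has only these two colors.

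Finally, $\partial\phi$ has even degrees, and apart from the two gates it lies in the forest $x$. It therefore consists of the gates and the two paths of $x$ joining their ends. The population bound follows from the weight bound.
\end{proof}

Given the cells, define the \emph{skeleton} $Z_i$ to be the smallest subtree of $x$ containing $Q_i$ and all color-$i$ vertices of $X$ that are not interior to a cell. Each such vertex lies on a path from (C2) or on some $\partial\phi$. Also, $\partial\phi\cap x$ is a forest whose odd-degree vertices are ends of gates. So each $Z_i$ has boundedly many leaves.

The components of $x-\bigcup_i Z_i$ are \emph{twigs}. Adjacent vertices share a face, so each twig consists of interior vertices of a single cell. All neighbors of a twig vertex lie in $X$. In particular, no branch from outside $X$ ends on a twig.

\subsection{Moves and phases}

To \emph{relax} a cell, unpin its faces and delete its twigs from the seed. By (W4), only the twig vertices can change color. If the cell is plain, all edges at these vertices join equal colors, so no color changes. If it is a ribbon, population at most $\delta$ moves between its two colors.

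List the colors in decreasing order of population. The \emph{top cluster} is the longest initial run in which consecutive populations differ by at most $s$. The procedure runs in phases. A phase that starts at complexity at most $L$ has four steps.
\begin{enumerate}
\item Apply the Cell Lemma with $\delta=\kappa/(L+\Delta)$, form the skeletons, and relax every plain cell.
\item While some pinned ribbon has both colors in the current top cluster, relax it. Then let $H$ be the top cluster.
\item If $H$ is not the set of all colors, \emph{push}: repeatedly retract the heaviest color in $H$, until the other colors have gained total population at least $s/4$. Then start a new phase.
\item If $H$ is the set of all colors, repeatedly retract the heaviest color $i$ with $Z_i\ne Q_i$. When there is none, stop.
\end{enumerate}
To \emph{retract} color $i$, remove from $Z_i$ a leaf $z$ not on $Q_i$, and act according to the following cases.

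\smallskip\noindent\underline{\it Case 1: $z\notin V(\cU)$.} No twig is attached to $z$, so it is a leaf of $x$. \emph{Release} it by deleting it from the seed.

\smallskip\noindent\underline{\it Case 2: $z$ is interior to a pinned cell.} Then $z$ becomes part of a twig, and the state does not change.

\smallskip\noindent\underline{\it Case 3: $z$ lies on $\partial\phi$ for a pinned ribbon $\phi$.} We claim that $z$ has a neighbor $y$ along $\partial\phi$ whose color is not in $H$. \emph{Hand over} $z$ by replacing the edge from $z$ to the rest of $Z_i$ with the edge $zy$. The set $X$ does not change, so this is one swap of the current forest.

To prove the claim, we maintain an invariant. On the boundary cycle of each pinned ribbon, the vertices with colors in $H$ form a proper, possibly empty, subpath that lies in one skeleton. This holds after step 2. A leaf of $Z_i$ can only be an end of such a subpath. So $y$ exists, and the handover preserves the invariant on every ribbon through $z$. Cases 1 and 2 do not touch these cycles.

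\smallskip
In a retraction only color $i$ loses population. By Lemma~\ref{lem:small}(b), it loses at most $2\kappa$ from branches ending at $z$. It also loses at most $\Delta$ twigs, each of population at most $\delta$. Hence \emph{every move transfers population at most $\zeta$, and at most one color has a net loss.}

\begin{lem}\label{lem:finished}
During steps 3 and 4, if $i\in H$ and $Z_i=Q_i$, then $m_i\le1/k+4\kappa$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:small}(c), it suffices to show that the twigs attached to $Q_i$ have population at most $2\kappa$. Each lies in a ribbon, so has population at most $\delta$. The $i$th tree of the seed has gained no edges in this phase. By (C3), at most $L$ of these twigs use an edge outside $F_0$, counting their attaching edges. The others lie in distinct components of $T_i-Q_i$. By Lemma~\ref{lem:petals}(i), the total is at most $\kappa+(L+2)\delta\le2\kappa$.
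\end{proof}

\subsection{Termination}

Write $e_\lambda(m)=\sum_i\max(m_i-\lambda,0)$.

\begin{lem}[Leveling Lemma]\label{lem:level}
Suppose $m'$ is obtained from $m$ by a sequence of transfers. Each takes at most $\zeta$ from one coordinate that is within $\alpha$ of the current maximum. Then for every $\lambda$,
\[
e_\lambda(m')\le\max\bigl(e_\lambda(m),\,k(\alpha+2\zeta)\bigr).
\]
Consequently $\sigma_j(m')\le\sigma_j(m)+k(\alpha+2\zeta)$ for every $j$.
\end{lem}
\begin{proof}
If the losing coordinate ends a transfer at or above $\lambda$, then $e_\lambda$ does not increase. Otherwise all coordinates were below $\lambda+\alpha+\zeta$ before the transfer, so they are below $\lambda+\alpha+2\zeta$ after it. This proves the first claim. The second follows from $\sigma_j=\min_\lambda(j\lambda+e_\lambda)$.
\end{proof}

\begin{lem}\label{lem:terminate}
The procedure is well defined and stops after $O(N)$ moves, with seed $Q_1\cup\dots\cup Q_k$. The complexity of its states and the number of gates in each phase are bounded.
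\end{lem}
\begin{proof}
At the start of a push, let $\mu$ be the smallest population in $H$. Every other color has population below $\mu-s$. Before each retraction, the average population in $H$ is at least $\mu-s/4$. Only the heaviest color loses, so all colors in $H$ stay at or above $\mu-s/4-\zeta$. The other colors stay below $\mu-3s/4+\zeta$. Thus the colors in $H$ remain the heaviest, by a margin of at least $s/4$.

It follows that the maximum population is at least $1/k+s/(4k)>1/k+4\kappa$. By Lemma~\ref{lem:finished}, the heaviest color can be retracted. Each retraction shrinks a skeleton, so the push ends within $N$ retractions.

Let $\Phi=\sum_{j=1}^k\sigma_j(m)\in[0,k]$. A push decreases $\sigma_{|H|}$ by at least $s/4$. By the Leveling Lemma with $\alpha=0$, it increases each other $\sigma_j$ by at most $2k\zeta$. So it decreases $\Phi$ by at least $s/4-2k^2\zeta\ge s/8$. A relaxation increases $\Phi$ by at most $k$ times the population it deletes from the seed. Deleted vertices never return, so all relaxations together increase $\Phi$ by at most $k$. Hence there are at most $16k/s$ pushes. In the last phase no cell is pinned after step 2, so step 4 releases everything except the footholds.

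It remains to bound the growth of complexity in one phase. Let $\Gamma$ consist of the seed at the start of the phase and its $g$ gates. Throughout the phase, both $x$ and $\partial\cU$ lie in $\Gamma[X]$. This gives (C3) with bound $L+g$. The graph $\Gamma[X]$ has at most $|X|+g$ edges, while $x$ has $|X|-k$. This gives (C1) with bound $g+k$. Finally, $X$ is the union of $V(\cU)$ and the current skeletons, which are subtrees of $x$ with boundedly many leaves. This gives (C2). Since the number of phases is bounded, so is the complexity.
\end{proof}

\subsection{Maintaining balance}

A relaxation or release may change many edges. We place the forests before and after it in a common set to which \eqref{eq:exchange} applies.

For a seed $x$ and a set $S\subseteq V$, partition $\Ext(x)$ according to the branches of the vertices of $S$. We call the parts \emph{$(x,S)$-classes}. Each class is itself of the form $\Ext(x^+)$, where $x^+$ consists of $x$ and those branches.

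Consider a relaxation or release that changes the seed from $x$ to $x'$. For the relaxation of $\phi$, let $S=V\setminus V(\phi)$. For the release of $z$, let $S$ be the union of all petal holes except the one given by Lemma~\ref{lem:small}(b). By (W4), $F(x,\omega)$ and $F(x',\omega)$ lie in the same $(x',S)$-class. We call it the \emph{class of the move}. Each of its members has the same colors as $F(x,\omega)$, except on a set of population at most $\zeta$.

\begin{lem}\label{lem:safe}
Every current forest, and every member of the class of a move, belongs to $\cF$.
\end{lem}
\begin{proof}
Call a color \emph{active} in a move if it is being retracted, or is one of the two colors of a ribbon being relaxed. Only active colors lose population. An active color is within $ks$ of the maximum at the start of the move. This is clear in steps 2 and 3. In step 4, if the retracted color is not the heaviest, then the maximum is at most $1/k+4\kappa$ by Lemma~\ref{lem:finished}. In that case all populations are within $4k\kappa\le ks$ of each other.

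Fix a move. Let $F'$ be the forest after it, or a member of its class. We show that the population vector of $F'$ is an $\eta$-successor of that of $F_0$.

Suppose color $i$ has been active, in this move or an earlier one. Since the start of the last such move, it has lost at most $\zeta$. By the Leveling Lemma, the maximum has grown by at most $k(ks+2\zeta)$ in that time. Passing to $F'$ changes each population by at most $\zeta$. So in $F'$, color $i$ is below the maximum by at most
\[
ks+k(ks+2\zeta)+3\zeta\le\eta .
\]

Suppose color $i$ has never been active. We claim that every path in $G$ from $T_i$ to $X$ first meets $X$ at a vertex of color $i$. This holds initially. It is preserved when a vertex of another color is released or handed over. If a relaxation deletes a twig of color $i$, then the cell is plain. Every neighbor of that twig is then in $X$ and has color $i$, so the claim is again preserved. Therefore all of $T_i$ has color $i$ in every extension of the seed, including $F'$.
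\end{proof}

\subsection{Putting it all together}\label{sec:together}

For $f:\cF\to\mathbb R$, let $\cE(f)=\sum_{F\sim F'}(f(F)-f(F'))^2$.

\begin{thm}\label{thm:poincare}
Fix a mesh, $k$, and a stable balance rule. For all large $n$, the set $\cF$ is nonempty, and every $f:\cF\to\mathbb R$ satisfies
\[
\sum_{F\in\cF}\bigl(f(F)-\bar f(\cF)\bigr)^2\le\poly\cdot\cE(f).
\]
\end{thm}

Let $L\ge k$ bound the complexities and gate counts in Lemma~\ref{lem:terminate}. Call a seed \emph{simple} if it satisfies (C1) and (C2) for some $\cU$. Call an $(x,S)$-class \emph{admissible} if it is contained in $\cF$, the seed $x$ is simple, and $S$ is one of the following:
\begin{itemize}[nosep]
\item a possibly empty union of holes from the finite list in Lemma~\ref{lem:petals};
\item a set $V\setminus V(\phi)$, where $\phi$ is a set of faces with $|\partial\phi\setminus x|\le L$.
\end{itemize}
These notions do not refer to $F_0$ or $\omega$. By Lemmas~\ref{lem:terminate} and~\ref{lem:safe}, the class of every move is admissible.

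\begin{lem}[Counting Lemma]\label{lem:count}
(a) Each $k$-forest extends at most $\poly$ simple seeds and lies in at most $\poly$ admissible classes.
(b) For each seed $x$, at most $\poly\cdot|\Ext(x)|$ $k$-forests $F_0$ have $|x\setminus F_0|\le L$.
\end{lem}
\begin{proof}
(a) An edge set with even degrees is determined by its edges outside a given forest $F$. A set of faces is determined by its boundary, up to complementation. So, given $F$, each of $\cU$ and $\phi$ is specified by at most $L$ edges and one bit. Paths of $F$ are specified by their ends, and $x=F[X]$. Finally, $x$, $S$ and $F$ determine the class.

(b) The image of $F_0$ in $G/X$ has at most $k$ components. Take a maximal acyclic subset of that image, and add at most $k-1$ edges to get a spanning tree of $G/X$. Together with $x$, this is a member of $\Ext(x)$ with at most $L+k$ edges outside $F_0$. All $k$-forests have the same number of edges, so each member of $\Ext(x)$ arises from at most $\poly$ forests $F_0$.
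\end{proof}

Fix $f$. For $F\in\cF$ define the \emph{cost}
\[
c(F)=\sum_{F'\sim F}\bigl(f(F)-f(F')\bigr)^2+\sum_{\text{admissible }\cK\ni F}\bigl(f(F)-\bar f(\cK)\bigr)^2,
\]
and put $c(F)=0$ for all other $k$-forests. By \eqref{eq:exchange} and Lemma~\ref{lem:count}(a),
\begin{equation}\label{eq:cost}
\sum_F c(F)\le\poly\cdot\cE(f).
\end{equation}

We now define the target. Independently for each $i$, choose a lasso $Y_i$ in $A_i$ with probability proportional to $\tau(A_i\setminus Y_i)$. Let $Y=Y_1\cup\dots\cup Y_k$, which is a simple seed, and let $\nu$ be its law. By planarity, in every member of $\Ext(Y)$ the tree containing $Y_i$ contains all of $B_i$. By \eqref{eq:blocks}, all populations are then within $2\kappa$ of $1/k$. So $\Ext(Y)\subseteq\cF$, and it is an admissible class with $S=\emptyset$. In particular, $\cF$ is nonempty. Put
\[
a=\EE_{Y\sim\nu}\,\bar f(\Ext(Y)).
\]
This number does not depend on $F_0$.

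\begin{lem}\label{lem:target}
Let $F_0\in\cF$ and $\omega\in\cA(F_0)$. Let $x$ be the union of the footholds, $S$ the union of the petal holes, and $\cK$ the $(x,S)$-class of $F=F(x,\omega)$. Then
\[
(f(F)-a)^2\le3c(F)+\poly\cdot\bar c(\cK).
\]
\end{lem}
\begin{proof}
Write $\cK=\Ext(x^+)$. By Lemma~\ref{lem:small}(a), the $i$th tree of $x^+$ lies in $B_i$ and contains all the petal holes in $B_i$. So in every member of $\cK$ the populations are within $2\kappa$ of $1/k$, and $\cK$ is admissible. Let $U$ be the set of vertices outside $x^+$. It contains every $A_i$, and $|\cK|=\tau(U)$.

Sample $Y\sim\nu$. Then sample one of the $\tau(U\setminus Y)$ spanning forests with $2k$ trees that extend $x^+\cup Y$ and keep its trees separate, uniformly at random. By Lemma~\ref{lem:exists} and $k$ applications of \eqref{eq:kot}, each outcome has probability
\[
\frac{\nu(Y)}{\tau(U\setminus Y)}\le\frac{O(1)}{\tau(U\setminus Y)}\prod_{i=1}^k\frac{\tau(A_i\setminus Y_i)}{\tau(A_i)}\le\frac{O(1)}{\tau(U)} .
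\]
Every vertex on or inside the fence of $Y_i$ lies in the tree containing $Y_i$ or the tree containing $Q_i$. So some edge joins these two trees. Add one such edge for each $i$, and call the result $F'$. Then $F'\in\cK\cap\Ext(Y)$.

The outcome is recovered from $F'$ by naming the ends of the lassos and the added edges. Hence $F'$ takes each value with probability at most $\poly/|\cK|$, and $\EE\,c(F')\le\poly\cdot\bar c(\cK)$. Comparing $f(F)$, $\bar f(\cK)$, $f(F')$ and $\bar f(\Ext(Y))$ in turn gives
\[
\bigl(f(F)-\bar f(\Ext(Y))\bigr)^2\le3c(F)+6c(F').
\]
Take expectations and apply Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Fix $F_0\in\cF$, and let $\mathcal X(F_0)$ be the set of simple seeds $x$ with $|x\setminus F_0|\le L$. For $\omega\in\cA(F_0)$, the procedure gives forests $F_0,F_1,\dots,F_r$ with $r=O(N)$. Each is $F(x,\omega)$ for some $x\in\mathcal X(F_0)$. Consecutive forests are equal, or differ by a swap, or share an admissible class. Hence
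\[
(f(F_t)-f(F_{t+1}))^2\le2c(F_t)+2c(F_{t+1}).
\]
By Cauchy--Schwarz and Lemma~\ref{lem:target}, on the event $\cA(F_0)$ we have
\[
(f(F_0)-a)^2\le\poly\Bigl(\bar c(\cK)+\sum_{x\in\mathcal X(F_0)}c(F(x,\omega))\Bigr).
\]
The sum runs over all of $\mathcal X(F_0)$, so it does not matter that the procedure chose its seeds after seeing $\omega$.

The right side is defined and nonnegative for every $\omega$, and $\Pr(\cA(F_0))$ is bounded below. We may therefore take its unconditional expectation, losing a constant factor. By (W2), $\EE\,c(F(x,\omega))=\bar c(\Ext(x))$. Since classes partition $\Ext(x)$, the expectation of $\bar c(\cK)$ equals this same quantity for the seed consisting of the footholds. Thus
\[
(f(F_0)-a)^2\le\poly\sum_{x\in\mathcal X(F_0)}\bar c(\Ext(x)).
\]
Sum over $F_0$. Applying parts (b) and (a) of the Counting Lemma, and then \eqref{eq:cost}, gives
\[
\sum_{F_0\in\cF}(f(F_0)-a)^2\le\poly\sum_{x\text{ simple}}\ \sum_{F\in\Ext(x)}c(F)\le\poly\sum_F c(F)\le\poly\cdot\cE(f).
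\]
Replacing $a$ by $\bar f(\cF)$ can only decrease the left side.
\end{proof}

\section{Mixing Time Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A lazy reversible chain with spectral gap $\gamma>0$ and smallest stationary probability $\pi_{\min}$ is irreducible, and mixes in $O(\gamma^{-1}\log(4/\pi_{\min}))$ steps~\cite[Chapter 12]{lp}. For each of our chains, $\pi_{\min}\ge2^{-|E|}\ge2^{-3N}$. So it suffices to bound the gaps. By Lemma~\ref{lem:stable}, Theorem~\ref{thm:poincare} applies.

\smallskip\noindent\underline{\it Forest walk.} Each swap has probability $1/(2|E|^2)$, so the gap is at least $1/\poly$.

\smallskip\noindent\underline{\it Swap ReCom.} View a function of plans as a function of forests. Its variance and its Dirichlet form are the same for swap ReCom as for the forest walk. So the gap is at least $1/\poly$. Dirichlet forms add under mixtures, which also proves the statement following Theorem~\ref{thm:main}.

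\smallskip\noindent\underline{\it Heat-bath ReCom.} A swap changing three districts would split one and merge the other two. For $k\ge3$ the merged district would have population greater than $2/k-2/k^2\ge1/k+1/k^2$, which is not permitted. So a swap changes at most two districts.

Call the set of plans in $\Omega$ with $k-2$ prescribed districts a \emph{fiber}. Let $f$ be a function of plans, and let $f_{\mathcal P}$ be its mean under $\pi$ on a fiber $\mathcal P$. Each swap stays in a fiber, and each forest has at most $|E|^2$ swaps. Hence
\[
\cE(f)\le\poly\sum_{\mathcal P}\sum_{P\in\mathcal P}\spn(P)\,(f(P)-f_{\mathcal P})^2 .
\]
The double sum is $2\binom k2|\cF|$ times the Dirichlet form of lazy heat-bath ReCom. So its gap is at least $1/\poly$.

\smallskip\noindent\underline{\it BUD walk.} Let $h$ be a function on its states. For each $F\in\cF$ choose a spanning tree $T_F\supseteq F$, and put $f(F)=h(T_F)$. Any two spanning trees containing $F$ are joined by at most $k-1$ BUD steps, through trees containing $F$.

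If $F\sim F'$, there are spanning trees $T\supseteq F$ and $T'\supseteq F'$ that are equal or one BUD step apart. Indeed, either $F\cup F'$ is acyclic, or $F$ and $F'$ have the same plan and can be completed by the same edges. So $T_F$ and $T_{F'}$ are joined by fewer than $2k$ BUD steps. Also, every state is within $k-1$ steps of some $T_F$.

Each transition lies on at most $\poly$ paths of these lengths, and has probability at least $1/\poly$. By Cauchy--Schwarz and Theorem~\ref{thm:poincare}, the sum $\sum_T(h(T)-\bar f(\cF))^2$ is at most $\poly$ times the sum of $(h(T)-h(T'))^2$ over BUD transitions. So the gap is at least $1/\poly$.
\end{proof}

Finally, we show that Theorem~\ref{thm:main}(a) does not extend to four districts. The obstruction is a plan with two districts exactly at the upper limit and two exactly at the lower limit.

\begin{prop}\label{prop:four}
Consider the $n\times n$ grid with equal populations, where $n$ is a large multiple of $20$. For $k=4$ and the rule $\pm\frac1{10}$, the forest walk and swap ReCom are reducible.
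\end{prop}
\begin{proof}
Let $h=n/2$ and $w=11n/20$. Number the columns $1,\dots,n$ and the rows $1-h,\dots,h$. Divide the columns beyond $w$ into upper and lower halves. These are two districts at the lower size limit.

The first $w$ columns form districts $P$ and $P'$. In the upper half, $P$ consists of:
\begin{itemize}[nosep]
\item columns $1$ and $w$, and row $h$;
\item the vertices of row $1$ in columns $2$, $3$, $w-3$, $w-2$ and $w-1$;
\item the box $[3,\lfloor w/2\rfloor]\times[2,h-2]$.
\end{itemize}
The rest of the upper half belongs to $P'$. The lower half is obtained by rotating through $180^\circ$ and exchanging $P$ with $P'$. Both districts are connected, and both are at the upper size limit.

Each vertex of $P$ in column $w$ is a cut vertex of $P$. It separates the box from the part of $P$ in the lower half, and each side has $(11/80+o(1))n^2$ vertices. The same holds for $P'$.

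A swap that changes the plan moves a subtree from one district to another. The small districts cannot give, and the large ones cannot receive. A subtree passed from a large district to a small one contains a vertex of column $w$. It therefore contains one entire side of that cut vertex. This is more than the $n^2/20$ vertices separating the two size limits. So the plan can never change, although $\Omega$ contains other plans.
\end{proof}

\end{document}
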